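\documentclass[reqno, 12pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}

\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\te}{\vartheta}
\renewcommand{\phi}{\varphi}
\newcommand{\hf}{\hat f}
\DeclareMathOperator{\Leb}{Leb}
\DeclareMathOperator{\cost}{cost}

\title{Jakobson's Theorem over an arbitrary base}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We study skew products whose fiber maps are multiples of one concave
map close to $4x(1-x)$. Fix any ergodic system in the base and any
family of forcing functions that are small in the mean. We prove that
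for almost every $C^2$ fiber map, and for most parameters, the skew
product has a positive Lyapunov exponent almost everywhere and a unique
absolutely continuous invariant probability measure. This includes the
cosine forcing over every irrational rotation, as well as pinched
systems.
\end{abstract}
\maketitle

\section{Introduction}

Let $R$ be a map of a space $B$ to itself. On $X=B\times[0,1]$ consider
the skew product
\begin{equation}\label{skew}
F(\te,x)=(R(\te),g(\te)f(x)),
\end{equation}
where $f$ is a concave map of $[0,1]$ with $f(0)=0$, and $g:B\to[0,1]$
is the \emph{forcing}. Alsed\`a and Misiurewicz~\cite{AM2}, continuing
the work in~\cite{Ke2} and~\cite{AM1}, found that the nonchaotic part of
the theory of such systems needs no information about $R$. If the
concavity is uniform and the trajectories stay to the left of the
so-called isoclinic point, then the nonpinched trajectories in a fiber
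approach each other, and the graph of a function attracts them. The
example $f(x)=4x(1-x)$, $g\equiv1$, which they mention, shows that some
restriction of this kind is necessary. We look at what happens near this
example, and ask whether there too an answer can be given without
knowing $R$.

For constant $g$ the answer is the theorem of Jakobson~\cite{Ja} (see
also~\cite{BC, Ts}). For most constants close to 1 there is an
absolutely continuous invariant measure with a positive Lyapunov
exponent. For nonconstant $g$, the known proofs draw randomness from the
forcing. Either the forcing is an independent noise with a density
(\cite{BY, Sh, BlY}), or the base map is expanding, as in the examples of
Viana~\cite{Vi} and their generalizations (\cite{BST, HS}).

No such randomness is available when $R$ is an irrational rotation.
Chaos in the quasiperiodically forced logistic map has long been observed
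numerically (see, e.g.,~\cite{HH, NPR}). However, we know of no proof of
it for a unimodal map with a quadratic critical point under the cosine
forcing. The closest result known to us is due to Bjerkl\"ov and
Eliasson~\cite{BE}. They obtain a positive exponent, for a set of
frequencies of positive measure, for a special $C^1$ circle map of degree
two whose derivative vanishes more slowly than any power.

We prove Jakobson's theorem for \emph{every} ergodic base. The base
carries only a measure, and the forcing is only measurable. Both are
given in advance and are never perturbed. We assume no independence,
expansion, invertibility or Diophantine condition. What has to be
typical is the single map $f$, common to all fibers: the theorem holds
for almost every $C^2$ map close to $4x(1-x)$. We do not prove it for
the polynomial $4x(1-x)$ itself, nor for almost every map of a higher
class of smoothness.

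The classical method follows the critical orbit and discards the
parameters for which it behaves badly. Here this cannot work. A new
critical orbit starts at every moment, and a slowly varying forcing
drives the system through periodic windows for all parameters. Therefore
we keep the badly behaving critical orbits and assign weights to them.
We show that the total loss of expansion is bounded by the sum of the
weights. To see that the weights are small on average we use the
following observation. One can move the critical point by about $2^{-j}$
while changing the map only by about $4^{-j}$. Whatever the forcing is,
a trajectory needs a time proportional to $j$ to notice this change.
Hence it is very unlikely to come within $2^{-j}$ of the critical point
in a time much shorter than $j^2$.

Several tools are borrowed. Bound periods and slow recurrence come from
Benedicks and Carleson~\cite{BC}. Perturbations with independent
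coefficients on all scales were used by Chulaevsky~\cite{Ch} for
Schr\"odinger operators. Our passage from expansion to an invariant
measure uses the hyperbolic times of~\cite{Al, ABV}; for earlier results
of this type see also~\cite{Ke1, AS}.

Section~\ref{sec-main} contains the main theorem and examples. In
Section~\ref{sec-one} we collect estimates for a single map. In
Section~\ref{sec-ns} we introduce the weights and prove an inequality
valid for an arbitrary sequence of maps. In Section~\ref{sec-typ} we
choose $f$ at random and estimate the weights, uniformly over all
sequences. The base comes back only in Section~\ref{sec-attr}, where we
construct the invariant measure and finish the proof.

\section{Chaotic Skew Products}\label{sec-main}

By a \emph{base} we mean a probability space $(B,\mu)$ with an ergodic
measure preserving map $R$. All logarithms are to the base 2.

Let $E$ be the Banach space of $C^2$ functions $f:[0,1]\to\R$ with
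$f(0)=f(1)=0$, with the norm $\|f\|=\max|f''|$. Let $U_r\subset E$ be
the open ball of radius $r$ centered at $4x(1-x)$. For $r\le1$ its
elements are strictly concave, and we write $\hf=f/\max f$. Given $f$
and a measurable function $\gamma:B\to[0,1]$, we set
\begin{equation}\label{system}
F(\te,x)=(R(\te),\gamma(\te)\hf(x)),\qquad
F^n(\te,x)=(R^n(\te),\psi_\te^n(x)).
\end{equation}
This is an equiconcave skew product in the sense of~\cite{AM2}.

\begin{definition}\label{chaotic}
Let $0<\delta<1$. The skew product~\eqref{system} will be called
\emph{$\delta$-chaotic} if it has the following properties.
\begin{enumerate}
\item There is exactly one invariant probability measure $\nu$ absolutely
continuous with respect to $\mu\times\Leb$. It is ergodic, and the time
averages of every bounded measurable function converge
$(\mu\times\Leb)$-almost everywhere to its integral with respect to $\nu$.
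\item There is $\Lambda\ge1-\delta$ such that
$\frac1n\log|(\psi^n_\te)'(x)|\to\Lambda$ for $(\mu\times\Leb)$-almost
every $(\te,x)$.
\item For almost every $\te$ and every sequence $(y_n)$, the set of $x$
with $|\psi_\te^n(x)-y_n|\to0$ has Lebesgue measure zero.
\end{enumerate}
\end{definition}

The exponent of $4x(1-x)$ is $\log 2=1$, so in (2) almost all of it
survives. By (3), the graph of a function from $B$ to $[0,1]$, measurable
or not, attracts only a set of measure zero in almost every fiber.

We use the standard meaning of ``almost every'' in a Banach space, that
is, prevalence~\cite{HSY}.

\begin{definition}
A property holds for \emph{almost every} $f\in U_r$ if the maps in $U_r$
for which it fails lie in a Borel set $N$, and some compactly supported
probability measure on $E$ vanishes on all translates of $N$.
\end{definition}

In particular, such a property holds on a dense subset of $U_r$. Here is
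our main result.

\begin{theorem}\label{main}
For every $\delta\in(0,1)$ there is $r>0$ with the following property.
Let $(B,\mu,R)$ be any base. Let $g_b:B\to[0,1]$, $0<b\le1$, be
functions, jointly measurable in $(b,\te)$, such that
\[
\int|\log g_b|\,d\mu=O(b)\quad\text{as }b\to0.
\]
Then for almost every $f\in U_r$ there is a measurable set
$\Omega\subset(0,1]^2$ with
\[
\lim_{\eps\to0}\frac{\Leb(\Omega\cap(0,\eps]^2)}{\eps^2}=1,
\]
such that for every $(a,b)\in\Omega$ the skew product
\[
F(\te,x)=\bigl(R(\te),\,(1-a)\,g_b(\te)\,\hf(x)\bigr)
\]
is $\delta$-chaotic.
\end{theorem}

The exceptional maps and parameters depend on the base and the forcing,
but the estimates of their measure do not (see Theorem~\ref{uniform}).
Some parameters have to be excluded, because already for $g_b\equiv1$
there are arbitrarily small $a$ for which the critical point is periodic.

\begin{example}
Let $R(\te)=\te+\omega$ on $\R/\Z$, and $g_b(\te)=1-b\sin^2\pi\te$. The
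fiber maps have the form
\[
x\mapsto(A+A'\cos2\pi\te)\,f(x).
\]
Thus, given any irrational $\omega$, Diophantine or Liouville, for almost
every $f\in U_r$ this family is $\delta$-chaotic for a set of pairs
$(A,A')$ of positive measure.
\end{example}

\begin{example}
Over the same rotation take
$g_b(\te)=\sin^2\pi\te/(b^2+\sin^2\pi\te)$. This forcing is analytic and
\emph{pinched}: the fiber over $0$ is mapped to a point of the invariant
circle $x=0$. Hence a dense set of fibers eventually collapses onto this
circle. Nevertheless the theorem applies. We get chaotic counterparts of
the pinched strange nonchaotic attractors of~\cite{Ke2, AM1}.
\end{example}

\section{Expansion and depth}\label{sec-one}

{}From now on we fix $\eta\in(0,10^{-3}]$ with $5\eta\le\delta$. The
letter $C$ stands for absolute constants.

We use the metric in which $4x(1-x)$ has constant slope 2. Let $\rho$ be
the measure $dx/\sqrt{x(1-x)}$ on $[0,1]$, and let $\rho(x,y)$ be the
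measure of the interval between $x$ and $y$. The total mass of $\rho$ is
$\pi$, and its density is at least 2.

Let $f\in U_1$ have critical point $c$, let $\gamma\in(0,1]$, and put
$\psi=\gamma\hf$ and $z=1/\gamma-1$. For $x\ne c$, the logarithm of the
slope of $\psi$ in our metric is
\[
\sigma(x)=\log\left(|\psi'(x)|
\sqrt{\frac{x(1-x)}{\psi(x)(1-\psi(x))}}\right),
\]
extended to $0$ and $1$ by continuity.

\begin{definition}
The \emph{depth} of $x\neq c$ is the integer $d=d(x)$ such that
$2^{-d}\le|x-c|<2^{1-d}$. The \emph{loss} at $x$ is
\[
e(x)=\frac12\log\frac{1-\psi(x)}{\gamma(1-\hf(x))}
=\frac12\log\left(1+\frac z{1-\hf(x)}\right).
\]
We also write $\bar e(d)=\frac12\log(1+4^dz)$, and we set $d(c)=\infty$,
$\sigma(c)=-\infty$.
\end{definition}

\begin{lemma}\label{one}
There is an absolute constant $C_0\ge1$ such that the following holds if
$r$ is small enough. For every $f\in U_{3r}$ and $\gamma\in(0,1]$ we have
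$-9<f''<-7$, $\frac78\le\max f\le\frac98$, $\frac13<c<\frac23$ and
$|\psi'|\le5$. Moreover, if $x\ne c$ has depth $d$, then
\begin{gather}
4^{-d}\le1-\hf(x)\le20\cdot4^{-d},\qquad
\bar e(d)-3\le e(x)\le\bar e(d),\label{quad}\\
|\sigma(x)-1+e(x)|\le\eta,\label{slope}\\
|\sigma'(x)|\le C_0/|x-c|\quad\text{if }0<x<1,\label{lip}\\
\rho(\psi(x),\psi(c))\le C_0\,2^{-d-\bar e(d)}.\label{sep}
\end{gather}
\end{lemma}

\begin{proof}
We have $\hf''=-8+O(r)$. Hence $c=\frac12+O(r)$, and each of the ratios
\[
\frac{\hf'(x)}{-8(x-c)},\qquad\frac{1-\hf(x)}{4(x-c)^2},\qquad
\frac{\hf(x)}{4x(1-x)}
\]
is $1+O(r)$. This gives the first assertions and~\eqref{quad}. It also
gives~\eqref{slope}, because
\[
\sigma(x)+e(x)=\frac12\log\frac{\hf'(x)^2\,x(1-x)}{\hf(x)(1-\hf(x))}.
\]

Next, write
\[
2\sigma(x)=\log\gamma+2\log|\hf'(x)|-\log\frac{\hf(x)}{x(1-x)}
-\log(1-\gamma\hf(x)).
\]
The third term has a bounded derivative, since
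$\hf(x)/x=\int_0^1\hf'(xt)\,dt$ and similarly for $\hf(x)/(1-x)$. The
derivatives of the second and fourth terms are bounded by
$C|\hf''/\hf'|$ and $C|\hf'|/(1-\hf)$. This proves~\eqref{lip}.

Finally, between $x$ and $c$ the loss is at least $e(x)$. Thus
by~\eqref{slope} we have $\rho(\psi(x),\psi(c))\le2^{2-e(x)}\rho(x,c)$.
Since $\rho(x,c)\le C2^{-d}$, inequality~\eqref{sep} follows
from~\eqref{quad}.
\end{proof}

We fix such an $r$. It will be the radius in Theorem~\ref{main}.

\section{Nonautonomous systems}\label{sec-ns}

In this section nothing is random. Fix $f\in U_{3r}$ and an arbitrary
sequence $(\gamma_k)_{k\ge0}$ in $(0,1]$. Put $\psi_k=\gamma_k\hf$, and
let $z_k,\sigma_k,e_k,\bar e_k$ refer to $\psi_k$. A trajectory starting
at time $k$ is a sequence $(x_i)_{i\ge k}$ with $x_{i+1}=\psi_i(x_i)$.
Along it we set
\[
S(k,n)=\sum_{k\le i<n}\sigma_i(x_i).
\]
Its \emph{itinerary} on $[k,n)$ records for each $k\le i<n$ whether $x_i$
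is on the left ($x_i<c$) or on the right ($x_i\ge c$).

We start with two general facts. The first one is the usual distortion
estimate.

\begin{lemma}\label{dist}
Let $J$ be the $\rho$-ball in $[0,1]$ with center $x_k$ and radius $t$,
and assume that
\begin{equation}\label{distcond}
t\sum_{k\le i<n}2^{S(k,i)+d(x_i)}\le\frac1{2C_0}.
\end{equation}
Then all trajectories starting in $J$ at time $k$ have the same itinerary
on $[k,n)$. For $k\le i\le n$ their sums $S(k,i)$ differ from the one for
$x_k$ by at most $1$.
\end{lemma}

\begin{proof}
Suppose that the last assertion holds up to some $i<n$. Then the image of
$J$ at time $i$ lies within the Euclidean distance
$t2^{S(k,i)}\le|x_i-c|/2$ of $x_i$. Hence it is on one side of $c$. On
it, by~\eqref{lip}, $\sigma_i$ differs from $\sigma_i(x_i)$ by at most
$2C_0t2^{S(k,i)+d(x_i)}$. By~\eqref{distcond}, the sum of those errors is
at most 1, so the assertion holds for $i+1$.
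\end{proof}

The second fact says that a Lebesgue typical trajectory cannot expand
more than it costs to describe its itinerary. By an \emph{alphabet} we
mean a countable set of letters with positive costs such that
$\sum2^{-\cost}\le1$. The cost of a word is the sum of the costs of its
letters.

\begin{lemma}\label{code}
Suppose that to every point $x_k$ of a set $Z$ a finite word is assigned.
Assume that none of those words is a proper initial part of another, and
that points with the same word have the same itinerary on $[k,n)$. Then
for every $K>0$ the inequality
\[
S(k,n)\le\cost(x_k)+K
\]
holds on $Z$ outside a set of Lebesgue measure at most $2^{1-K}$.
\end{lemma}

\begin{proof}
The map $\psi_{n-1}\circ\dots\circ\psi_k$ is one-to-one on the set of
points with a given itinerary, so the integral of $2^{S(k,n)}$ over this
set with respect to $\rho$ is at most $\pi$. Hence the exceptional points
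with a given word lie in a set of $\rho$-measure at most
$\pi2^{-\cost-K}$. By the assumption on the words, the sum of
$2^{-\cost}$ over them is at most 1 (Kraft's inequality). It remains to
use $\Leb\le\rho/2$.
\end{proof}

Now we define the weights. Fix an integer $D$. Below, ``large'' means
larger than a constant that depends only on $\eta$, and we assume that
$D$ is large. Put
\[
\alpha=1-4\eta,\qquad u_k=\log(1+4^Dz_k).
\]
Then
\begin{equation}\label{u}
|\log\gamma_k|\le u_k\le4^D|\log\gamma_k|,\qquad
2\bar e_k(d)\le\begin{cases}u_k&\text{if }d\le D,\\
u_k+2d&\text{if }d>D.\end{cases}
\end{equation}

The \emph{$k$-th critical orbit} is the trajectory $(v_i)_{i>k}$ that
starts at time $k+1$ at the point $\psi_k(c)=\gamma_k$. Let $T_k(L)$ be
the sum $S(k+1,k+1+L)$ along it.

\begin{definition}
We define good pairs $(k,d)$ and \emph{weights} $w_d(k)$ by induction on
$d$, starting with $w_D(k)=2u_k$. For $d>D$ the pair $(k,d)$ is
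\emph{good} if for all integers $1\le L\le d^{5/4}$ the $k$-th critical
orbit satisfies
\begin{gather}
d(v_{k+L})\le d^{3/4},\label{G1}\\
\min\{T_k(L),2T_k(L)\}\ge(\alpha+2d^{-1/10})L-d^{4/5}-u_k
-\sum_{i=k+1}^{k+L}w_{d-1}(i).\label{G2}
\end{gather}
Otherwise it is \emph{bad}. We set $w_d(k)=w_{d-1}(k)$ if $(k,d)$ is
good, and $w_d(k)=w_{d-1}(k)+2d$ if it is bad. Finally,
$w(k)=\lim_{d\to\infty}w_d(k)\in[0,\infty]$.
\end{definition}

Thus a critical orbit is allowed to expand slowly, or even to contract,
as long as the weights from smaller depths account for it. In the next
theorem the weights appear with the same coefficient 1 as in~\eqref{G2}.
This is why the errors do not multiply as we pass from one scale to the
next.

\begin{theorem}\label{key}
Let $\Delta\ge D$ be an integer and let $k<n$. Let $Z$ be the set of
points $x_k$ such that $d(x_i)\le\Delta$ for $k\le i<n$, and put
\[
Q=(\alpha+\Delta^{-1/10})(n-k)-4\Delta-\sum_{k\le i<n}w_\Delta(i).
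\]
Then $2S(k,n)\ge Q$ on $Z$. Moreover, for every $K>0$ we have
$S(k,n)\ge Q-K$ on $Z$ outside a set of Lebesgue measure at most
$2^{1-K}$.
\end{theorem}

\begin{proof}
We will assign words to the points of $Z$, as in Lemma~\ref{code}, so
that
\begin{equation}\label{twice}
2S(k,n)-\cost(x_k)\ge Q.
\end{equation}
This gives the first assertion at once. It gives the second one when we
substitute $\cost(x_k)\ge S(k,n)-K$.

First we define bound periods. For a good pair $(i,d)$ let $L(i,d)$ be
the least integer $L\in[1,d^{5/4}]$ such that
\begin{equation}\label{recover}
T_i(L)\ge d+\bar e_i(d)-d^{4/5}.
\end{equation}
If there is none, let $L(i,d)=\lfloor d^{5/4}\rfloor$. Suppose that
$d(x_i)=d$. By~\eqref{sep}, the point $x_{i+1}$ lies within the
$\rho$-distance $t=C_02^{-d-\bar e_i(d)}$ of $\gamma_i$. Apply
Lemma~\ref{dist} to the first $L(i,d)$ steps of the $i$-th critical
orbit. By~\eqref{G1} and the minimality of $L(i,d)$, the left-hand side
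of~\eqref{distcond} is at most $C_0d^{5/4}2^{d^{3/4}-d^{4/5}}$, which is
small since $d>D$. Therefore at times $i+1,\dots,i+L(i,d)$ our trajectory
has the itinerary of the $i$-th critical orbit. Using
also~\eqref{quad} and~\eqref{slope} at time $i$, we get
\begin{equation}\label{bound}
S(i,i+1+L)\ge T_i(L)-\bar e_i(d)-1\qquad\text{for }0\le L\le L(i,d).
\end{equation}

Now take $x_k\in Z$ and cut $[k,n)$ into blocks, from left to right.
Suppose that a block starts at time $i$, and let $d=d(x_i)$. If $d\le D$
or $(i,d)$ is bad, then the block is \emph{short}. It consists of $i$
alone, its letter is the side of $x_i$, and its cost is $1+\eta$.
Otherwise the block is \emph{long}. It consists of the times
$i,\dots,i+L$, where $L=\min\{L(i,d),n-1-i\}$. Its letter is the side of
$x_i$ together with $d$, and its cost is $2\log d$. Those letters form an
alphabet, since $2^{-\eta}+2\sum_{d>D}d^{-2}\le1$. Reading the word from
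the left we recover the blocks and the itinerary, and the word ends
exactly when the blocks reach $n$. Hence the assumptions of
Lemma~\ref{code} hold.

For a block $I$ put
\[
G(I)=2\sum_{j\in I}\sigma_j(x_j)-\cost(I)+\sum_{j\in I}w_\Delta(j)
-(\alpha+\Delta^{-1/10})\,\#I.
\]
To prove~\eqref{twice} it is enough to show that $G(I)\ge-4\Delta$ for
the last block and $G(I)\ge0$ for all others.

If $I=\{i\}$ is short, then $2e_i(x_i)\le w_\Delta(i)$
by~\eqref{quad},~\eqref{u} and the definition of the weights. Hence,
by~\eqref{slope},
\[
G(I)\ge2(1-\eta)-(1+\eta)-\alpha-\Delta^{-1/10}
=\eta-\Delta^{-1/10}\ge0.
\]

Let $I=\{i,\dots,i+L\}$ be long, and write $T=T_i(L)$,
$\bar e=\bar e_i(d)$. By~\eqref{u} we always have
\[
2T-2\bar e\ge2T-u_i-2d.
\]
If~\eqref{recover} holds for our $L$, then
$T-2\bar e\ge d-\bar e-d^{4/5}\ge-u_i-d^{4/5}$, and so
\[
2T-2\bar e\ge T-u_i-d^{4/5}.
\]
We combine those inequalities with~\eqref{bound} and with~\eqref{G2},
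which holds trivially also for $L=0$. Since $w_\Delta(i)\ge2u_i$ and
$D<d\le\Delta$, we obtain
\[
G(I)\ge\begin{cases}
d^{-1/10}L-4d^{4/5}&\text{if~\eqref{recover} holds},\\
d^{-1/10}L-4d&\text{in all cases.}
\end{cases}
\]
If~\eqref{recover} holds, then $L\ge d/2$, because $T\le(1+\eta)L$. Thus
$G(I)\ge0$. If $L=\lfloor d^{5/4}\rfloor$, then again $G(I)\ge0$. In the
remaining case $L<L(i,d)$. Then the block is the last one, and
$G(I)\ge-4\Delta$.
\end{proof}

\section{Typical fiber map}\label{sec-typ}

We now choose $f$ at random, once for all times, and show that bad pairs
are unlikely.

Fix a $C^\infty$ function $\chi:\R\to[0,1]$, equal to 1 on $[-2,2]$ and
to 0 outside $(-3,3)$. Set
\begin{equation}\label{xi}
\xi(x)=\sum_{j\ge j_0}\ \sum_{i=2^{j-2}}^{3\cdot2^{j-2}}
\frac{s_{j,i}+t_{j,i}\,(2^jx-i)}{j^24^j}\,\chi(2^jx-i),
\end{equation}
where the coefficients $s_{j,i},t_{j,i}$ are independent and uniformly
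distributed in $[-1,1]$. For each $j$ the inner sum has norm at most
$Cj^{-2}$. Hence we can fix $j_0\ge10$ so that always $\|\xi\|<r$. The
function $\xi\in E$ depends continuously on the coefficients in the
product topology, so its distribution $\PP$ has compact support. In this
section
\[
f=f_0+\xi,\qquad M=\max f,
\]
where $f_0\in U_{2r}$ is arbitrary and fixed. No estimate will depend on
$f_0$.

We will vary one term of~\eqref{xi} at a time. Fix $j\ge j_0$. For each
$i$ write $(s,t)=(s_{j,i},t_{j,i})$. Those two coefficients influence $f$
only on the interval
\[
I_i=[(i-3)2^{-j},(i+3)2^{-j}].
\]
Let $A_i$ be the event that $|c-i2^{-j}|\le2^{-j}$ for some choice of
$(s,t)\in[-1,1]^2$, the other coefficients being unchanged. This event
does not depend on $(s,t)$.

\begin{lemma}\label{bump}
The events $A_i$ cover the probability space, and $\sum_i\PP(A_i)\le5$.
If the other coefficients are fixed so that $A_i$ holds, then
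\begin{enumerate}
\item $|c-i2^{-j}|<2\cdot2^{-j}$ for all $(s,t)$;
\item $c$ depends only on $t$, and $dc/dt\ge2^{-j}/(9j^2)$;
\item $j^24^jM=s+M_0(t)$, where $|M_0'|\le2$.
\end{enumerate}
\end{lemma}

\begin{proof}
On the interval $|x-i2^{-j}|\le2\cdot2^{-j}$ the term under consideration
is affine, with slope $j^{-2}2^{-j}t$. For the choice of $(s,t)$ from the
definition of $A_i$, the derivative $f'$ has opposite signs at the ends
of this interval, and its absolute value there is at least
$7\cdot2^{-j}$. Changing $(s,t)$ does not change those signs, which
gives (1). Differentiating the equation $f'(c)=0$ we get (2), and
differentiating $M=f(c)$ we get (3). The events $A_i$ cover the space
because $1/3<c<2/3$. By (1), at most five of them hold simultaneously.
\end{proof}

The next lemma makes precise the observation from the introduction.

\begin{lemma}\label{slow}
Fix a sequence $(\gamma_k)$ in $(0,1]$ and a point $x_0$, both not
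depending on $\xi$. If $N$ is large, then
\[
\PP\Bigl(\max_{0\le n<N}d(x_n)>N^{3/5}\Bigr)\le N^{-5}.
\]
\end{lemma}

\begin{proof}
Let $n(j)$ be the first $n$ with $|x_n-c|\le2^{-j}$, and put
$p=\lceil N^{1/10}\rceil$. The function $n(j)$ is nondecreasing. If the
event in question occurs, then $n(j)<N$ for all integers $j\le N^{3/5}$.
The interval $[N^{3/5}/2,N^{3/5}]$ contains at least $N^{1/2}/4$
nonoverlapping intervals $[j-3,j+p]$ with integer $j$. For one of them
$n(j+p)-n(j-3)\le4N^{1/2}$, and hence
\begin{equation}\label{quick}
n(j+p)\le n(j-3)+j/10<\infty.
\end{equation}

Let us estimate the probability of~\eqref{quick} for a given
$j\in[N^{3/5}/2,N^{3/5}]$. Fix $i$ and all coefficients except $(s,t)$ so
that $A_i$ holds. Then fix also the value of $M$. The maps $\hf$ that
correspond to the remaining choices of $(s,t)$ coincide outside $I_i$.
Therefore the first time $n_0$ at which the trajectory enters $I_i$, and
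the point $x_{n_0}$, are the same for all of them. By
Lemma~\ref{bump}(1) we have $n(j-3)\le n_0\le n(j+p)$.
Thus~\eqref{quick} implies that
\[
|x_{n_0+l}-c|\le2^{-j-p}\qquad\text{for some }0\le l\le j/10.
\]

Any two of our maps $\hf$ differ by at most $8j^{-2}4^{-j}/M\le4^{-j}$,
and they are Lipschitz with constant 5. So for $l\le j/10$ the possible
positions of $x_{n_0+l}$ form a set of diameter at most
$5^l4^{-j}\le2^{-7j/4}\le2^{-j-p}$. Consequently,~\eqref{quick} forces
$c$ to lie in a fixed union of at most $j$ intervals of length
$4\cdot2^{-j-p}$. By Lemma~\ref{bump}(2), it forces $t$ to lie in a set
of measure at most $36j^32^{-p}$.

This holds for every value of $M$. By Lemma~\ref{bump}(3), the change of
variables $(s,t)\mapsto(j^24^jM,t)$ preserves area, and its first
coordinate ranges over an interval of length at most 6. Hence the
conditional probability of~\eqref{quick} given $A_i$ is at most
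$Cj^32^{-p}$. Summing over $i$ and $j$ we get the bound
$CN^42^{-p}\le N^{-5}$.
\end{proof}

To obtain~\eqref{G2} we move the critical value instead of the critical
point. A critical orbit that avoids $I_i$ is then a trajectory of a fixed
system with a random starting point, and Theorem~\ref{key} applies to it.

Let $\eps>0$ be small, and let $a$ be uniformly distributed in $[0,\eps]$
and independent of $\xi$. {}From now on
\[
D=\left\lfloor\tfrac14\log(1/\eps)\right\rfloor.
\]

\begin{theorem}\label{rare}
Fix an arbitrary sequence $(g_k)$ in $(0,1]$, and put
$\gamma_k=(1-a)g_k$. If $\eps$ is smaller than a constant depending only
on $\eta$, then for every $k$ and $d>D$ the pair $(k,d)$ is bad with
probability at most $d^{-4}$. In particular, the expectation of
$w(k)-2u_k$ is at most $D^{-2}$.
\end{theorem}

\begin{proof}
For fixed $a$, the starting point $\gamma_k$ of the $k$-th critical orbit
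does not depend on $\xi$. By Lemma~\ref{slow} with
$N=\lfloor d^{5/4}\rfloor$, the probability that~\eqref{G1} fails for
some $L$ is at most $d^{-5}$. Fix $L\le d^{5/4}$. Let $V$ be the event
that~\eqref{G1} holds for all lengths, while~\eqref{G2} fails for this
$L$. Put $\Delta=\lfloor d^{3/4}\rfloor$.

If $\Delta\le D$, then $V$ is empty. Indeed, by~\eqref{quad},
\eqref{slope}, \eqref{u} and~\eqref{G1}, both $T_k(L)$ and $2T_k(L)$ are
at least $(1-\eta)L-\sum_{i=k+1}^{k+L}u_i$, and
$1-\eta\ge\alpha+2d^{-1/10}$.

Assume that $\Delta>D$. Then $1/\eps\le16^\Delta$. We replace the
variable $a$ by $\lambda=(1-a)/M\in[1/2,2]$, so that
$\psi_n=\lambda g_nf$. For fixed $\xi$ we have $|da|=M\,d\lambda$. Hence
the probability of $V$ is at most
\begin{equation}\label{lambda}
\frac2\eps\int_{1/2}^2\PP(V_\lambda)\,d\lambda,
\end{equation}
where $V_\lambda$ is the set of $\xi$ for which $a=1-\lambda M$ belongs
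to $[0,\eps]$ and $(\xi,a)\in V$.

Put $j=\Delta+3$. Fix $\lambda$, $i$, and all coefficients except
$s=s_{j,i}$ so that $A_i$ holds. Let $\Sigma$ be the set of $s$ for which
$\xi\in V_\lambda$, and suppose that it is not empty. Every $s\in\Sigma$
determines a nonautonomous system, with its own weights. Let $W(s)$ be
the sum of weights in~\eqref{G2} for this system, and choose
$s_0\in\Sigma$ with $W(s_0)\le\inf_\Sigma W+1$. Let $Z$ and $Q$ be given
by Theorem~\ref{key} for the system of $s_0$, the depth $\Delta$ and the
time interval $[k+1,k+1+L)$.

Take $s\in\Sigma$. The systems of $s$ and $s_0$ have the same critical
point $c$, and their maps coincide outside $I_i$. The interval $I_i$ lies
within $5\cdot2^{-j}$ of $c$, while by~\eqref{G1} the points
$v_{k+1},\dots,v_{k+L}$ of the critical orbit for $s$ are at least
$2^{-\Delta}=8\cdot2^{-j}$ away from $c$. Hence those points form also a
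trajectory of the system of $s_0$, with the same sum $T=T_k(L)$. Its
starting point $\lambda g_kM(s)$ belongs to $Z$.

Since $d$ is large, we have $\Delta\le d-1$,
$\Delta^{-1/10}\ge2d^{-1/10}$ and $4\Delta+1\le d^{4/5}/2$. Moreover,
$u_k\ge|\log g_k|$ and $W(s)\ge W(s_0)-1$. So the failure of~\eqref{G2}
for $s$ gives
\[
\min\{T,2T\}<Q-K,\qquad\text{where }K=\tfrac12d^{4/5}+|\log g_k|.
\]
By the first assertion of Theorem~\ref{key} we have $2T\ge Q$, and
therefore $T<Q-K$. By the second one, the points $\lambda g_kM(s)$,
$s\in\Sigma$, lie in a set of measure at most $2g_k2^{-d^{4/5}/2}$. Now
Lemma~\ref{bump}(3) yields
\[
\Leb(\Sigma)\le4j^24^j2^{-d^{4/5}/2}.
\]

We sum over $i$, substitute into~\eqref{lambda}, and sum over $L$. The
result is at most $Cd^{5/4}\Delta^2\,64^\Delta\,2^{-d^{4/5}/2}$. This is
less than $d^{-5}$, because $\Delta\le d^{3/4}$. Thus $(k,d)$ is bad with
probability at most $2d^{-5}\le d^{-4}$. The last assertion follows,
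since $\sum_{d>D}2d\cdot d^{-4}\le D^{-2}$.
\end{proof}

\section{Chaotic Equiconcave Attractors}\label{sec-attr}

We return to the skew product~\eqref{system}, with $f\in U_{3r}$ and
$\log\gamma$ integrable. After changing $\gamma$ on a set of measure zero
we may assume that it is positive. Every $\te$ gives a sequence
$\gamma_k=\gamma(R^k(\te))$. We write $S_n(\te,x)$ for the sum $S(0,n)$
along the trajectory of $x_0=x$. We use the probability measure
$m=\mu\times\rho/\pi$, which is equivalent to $\mu\times\Leb$.

\begin{definition}
The skew product will be called \emph{expanding} if
\[
\liminf_{n\to\infty}\frac{S_n(\te,x)}n\ge1-5\eta\qquad
\text{for $m$-almost every }(\te,x).
\]
\end{definition}

\begin{theorem}\label{uniform}
There is $\eps_0>0$, depending only on $\eta$, such that the following
holds for $\eps<\eps_0$. Take any $f_0\in U_{2r}$, any base, and any
measurable $g:B\to(0,1]$ with $\int|\log g|\,d\mu\le\eps^{3/4}$. Then the
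skew product with $f=f_0+\xi$ and $\gamma=(1-a)g$ is expanding for all
$(\xi,a)$ outside a set of probability at most $2/(\eta D^2)$.
\end{theorem}

\begin{proof}
Whether $(k,d)$ is good is a Borel condition on $f$ and on finitely many
of the numbers $\gamma_k,\gamma_{k+1},\dots$, and this condition is the
same for all $k$. Hence $u_k=u(R^k(\te))$ and $w(k)=w(R^k(\te))$ for some
functions $u$ and $w$, jointly measurable in $(\xi,a,\te)$.
By~\eqref{u},
\[
\int2u\,d\mu\le2\eps^{-1/2}(2\eps+\eps^{3/4})\le\eta/2.
\]
By Theorem~\ref{rare} and Fubini's theorem, the expectation of
$\int(w-2u)\,d\mu$ is at most $D^{-2}$. So outside a set of probability
at most $2/(\eta D^2)$ we have
\begin{equation}\label{meanw}
\int w\,d\mu\le\eta.
\end{equation}
Next, by Lemma~\ref{slow}, the Borel--Cantelli lemma and Fubini's
theorem, almost every $(\xi,a)$ has the property that for $m$-almost
every $(\te,x)$
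\begin{equation}\label{shallow}
\max_{i<n}d(x_i)\le n^{3/5}\qquad\text{for all sufficiently large }n.
\end{equation}

Fix $(\xi,a)$ with both properties. For each $\te$ and each sufficiently
large $n$ apply Theorem~\ref{key} on $[0,n)$ with
$\Delta=\lfloor n^{3/5}\rfloor$ and $K=\sqrt n$. The measures of the
exceptional sets are summable. So by~\eqref{shallow}, for almost every
$(\te,x)$ we have eventually
\[
S_n(\te,x)\ge\alpha n-4n^{3/5}-\sqrt n-\sum_{k<n}w(R^k(\te)).
\]
Birkhoff's theorem and~\eqref{meanw} give
$\liminf S_n/n\ge\alpha-\eta=1-5\eta$.
\end{proof}

It remains to show that an expanding skew product is $\delta$-chaotic.
For $\tau>0$ let us call $n\ge1$ a \emph{$\tau$-hyperbolic time} of
$(\te,x)$ if $S_n(\te,x)\ge n/2$ and~\eqref{distcond} holds with $k=0$
and $t=\tau2^{-S_n(\te,x)}$.

\begin{lemma}\label{hyp}
There is $\tau\in(0,1)$ such that if $F$ is expanding, then for almost
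every point the $\tau$-hyperbolic times have lower density at least
$1/6$.
\end{lemma}

\begin{proof}
First we show that large depths contribute little on average. Choose an
integer $K\ge5$ with $2^{-\eta}+2^{-K/2}\le1$. Code the itinerary on
$[0,n)$ from left to right. Use one letter of cost $K/2$ for $K$
consecutive left symbols whenever this is possible, and otherwise use a
letter of cost $1+\eta$ for a single symbol. Let $N_n$ be the total
length of the maximal runs of left symbols in $[0,n)$ that have length at
least $K$. The letters of the first kind cover at least $N_n/2$ symbols,
so the cost of the word is at most $(1+\eta)n-N_n/4$. By
Lemma~\ref{code} and the Borel--Cantelli lemma, almost everywhere $S_n$
is eventually bounded by this cost plus $\sqrt n$. Since $F$ is
expanding, almost everywhere
\begin{equation}\label{runs}
\limsup_{n\to\infty}\frac{N_n}n\le24\eta,\qquad
\limsup_{n\to\infty}\frac1n\sum_{i<n}e_i(x_i)\le6\eta,
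\end{equation}
where the second inequality comes from~\eqref{slope}.

Consider a trajectory that avoids $c$, satisfies~\eqref{runs}, and has
$\liminf S_n/n\ge1-5\eta$. Write $d_i=d(x_i)$ and $e_i=e_i(x_i)$. If
$x_{i+1}$ is on the right, let $\ell_i\ge0$ be the number of consecutive
left symbols starting at time $i+2$. It is finite by~\eqref{runs}, and
\[
1/3\le x_{i+2+\ell_i}\le5^{\ell_i+1}(1-x_{i+1}).
\]
If $x_{i+1}$ is on the left, put $\ell_i=0$. In both cases
$1-x_{i+1}\ge5^{-\ell_i}/15$. By~\eqref{quad} and the definition of the
loss, $1-x_{i+1}\le4^{e_i}\cdot20\cdot4^{-d_i}$. Hence
\[
d_i\le e_i+2\ell_i+5.
\]
Put $K'=4K+10$. Let $d_i^*=d_i$ if $d_i>K'$, and $d_i^*=0$ otherwise.
Then $d_i^*\le2e_i$ if $\ell_i<K$, and $d_i^*\le e_i+3\ell_i$ if
$\ell_i\ge K$.

The runs counted by different $\ell_i$ are disjoint. By~\eqref{runs}, for
sufficiently large $n$ those with $i<n$ end before time $2n$. Therefore
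\[
\limsup_{n\to\infty}\frac1n\sum_{i<n}d_i^*\le
\limsup_{n\to\infty}\frac1n\Bigl(2\sum_{i<n}e_i+3N_{2n}\Bigr)
\le156\eta.
\]

We finish with the argument of Pliss. Put
$Y_n=\sum_{i<n}(\sigma_i(x_i)-d_i^*-\frac12)$. We have
$\liminf Y_n/n\ge\frac12-161\eta\ge\frac14$ and $Y_{n+1}-Y_n\le\frac32$.
Hence the times $n$ at which $Y_n=\max_{i\le n}Y_i$ have lower density at
least $1/6$. At such a time $S_n\ge n/2$, and
\[
S(i,n)\ge\frac{n-i}2+d_i-K'\qquad\text{for all }i<n.
\]
So the left-hand side of~\eqref{distcond} is at most
$\tau\sum_{i<n}2^{K'-(n-i)/2}\le3\tau2^{K'}$. It suffices to take
$\tau=2^{-K'}/(6C_0)$.
\end{proof}

\begin{theorem}\label{acip}
Every expanding skew product is $\delta$-chaotic.
\end{theorem}

\begin{proof}
Fix $\tau$ from Lemma~\ref{hyp}. If $n$ is a hyperbolic time of
$(\te,x)$, let $J_n(x)$ be the open $\rho$-ball in $[0,1]$ with center
$x$ and radius $\tau2^{-S_n(\te,x)}$. By Lemma~\ref{dist}, the map
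$\psi^n_\te$ is monotone on $J_n(x)$, and its slope there is within a
factor 2 of $2^{S_n(\te,x)}$. In particular, the image of $J_n(x)$ has
$\rho$-length at least $\tau/2$. If $x$ is a density point of a set
$A\subset[0,1]$, then
\begin{equation}\label{fill}
\rho\bigl(\psi_\te^n(J_n(x))\setminus\psi_\te^n(A)\bigr)\to0
\end{equation}
along the hyperbolic times.

\emph{Existence of $\nu$.} Let $H_n\subset X$ be the set of points for
which $n$ is a hyperbolic time. For such a point and a Borel set
$A\subset[0,1]$ we have
\[
\rho\bigl(J_n(x)\cap(\psi_\te^n)^{-1}(A)\bigr)
\le\frac2\tau\,\rho(J_n(x))\,\rho(A).
\]
Every compact subset of a fiber of $H_n$ can be covered by finitely many
intervals $J_n(x)$ with multiplicity at most 2. Since $R$ preserves
$\mu$, it follows that the density of $F^n_*(m|_{H_n})$ with respect to
$m$ is at most $C_1=4\pi/\tau$.

Let $P$ be the transfer operator of $F$ on $L^1(m)$, and put
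$h_N=\frac1N\sum_{n=1}^NP^n1$. Then $\|Ph_N-h_N\|_1\le2/N$. By the above
bound, Lemma~\ref{hyp} and Fatou's lemma,
\[
\liminf_{N\to\infty}\int\min\{h_N,C_1\}\,dm\ge
\liminf_{N\to\infty}\frac1N\sum_{n=1}^Nm(H_n)\ge\frac16.
\]
By the theorem of Koml\'os~\cite{Ko}, every bounded sequence in $L^1$ has
a subsequence whose arithmetic means converge almost everywhere to an
integrable function. Let $h$ be such a limit for $(h_N)$. By concavity of
the minimum and bounded convergence, $\int\min\{h,C_1\}\,dm\ge1/6$.
Fatou's lemma for the positive operator $P$ gives $Ph\le h$. Since $P$
preserves integrals, $Ph=h$. Normalizing $h\,dm$ we get an absolutely
continuous invariant probability measure $\nu$.

\emph{Ergodicity.} Let $A=F^{-1}(A)$ and $m(A)>0$, and let $A_\te$ denote
the fibers of $A$. We claim that for almost every $\te$ the set $A_\te$
contains an interval, up to measure zero. Let $\kappa(\te)$ be the
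minimum of $\rho(J\setminus A_\te)$ over the intervals $J$ of
$\rho$-length $\tau/2$. By~\eqref{fill}, for a set of $\te$ of positive
measure we have $\kappa(R^n(\te))\to0$ along a set of times of lower
density at least $1/6$. By Birkhoff's theorem,
$\mu\{\kappa<1/l\}\ge1/6$ for every $l$, and so $\mu\{\kappa=0\}\ge1/6$.
The set of $\te$ with the claimed property is mapped by $R$ into itself.
Since $\mu$ is ergodic, the claim follows.

Take $\te$ such that $\liminf S_n(\te,x)/n\ge1-5\eta$ for almost every
$x$, and let $J$ be any nondegenerate interval. Let $N(J,n)$ be the
number of $i<n$ for which $c$ is an interior point of $\psi_\te^i(J)$.
Then $\psi_\te^n$ has at most $2^{N(J,n)}$ intervals of monotonicity on
$J$, so
\[
\int_J2^{S_n(\te,x)}\,d\rho(x)\le\pi2^{N(J,n)}.
\]
Hence $N(J,n)>n/2$ for all sufficiently large $n$. Thus for any two
intervals there is a time at which both images are neighborhoods of $c$.
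If the complement of $A$ had positive measure, we could apply this to an
interval in $A_\te$ and an interval in its complement, and get a
contradiction. So $m(A)=1$.

It follows that every absolutely continuous invariant probability measure
is ergodic. For a bounded measurable function, the set where its time
averages converge to its integral with respect to $\nu$ is invariant and
has positive measure $m$. So it has full measure. This also shows that
$\nu$ is unique, and proves (1) of Definition~\ref{chaotic}.

\emph{The exponent.} The function $\log|(\psi_\te^1)'(x)|$ is bounded
from above. Hence its time averages converge $\nu$-almost everywhere to a
constant $\Lambda\in[-\infty,\infty)$. For $m$-almost every point the
trajectory avoids $0$, $c$ and $1$, so all terms are finite. By
ergodicity, the convergence therefore holds $m$-almost everywhere.
Moreover,
\[
\log|(\psi_\te^n)'(x)|=S_n(\te,x)+\frac12\log\frac{x_n(1-x_n)}{x(1-x)}.
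\]
By Poincar\'e's recurrence theorem, $\nu$-almost everywhere the last term
is bounded along a subsequence. Thus $\Lambda\ge1-5\eta\ge1-\delta$,
which is (2).

\emph{No attracting sequence.} Take $\te$ such that almost every $x$ has
infinitely many hyperbolic times. Suppose that $|\psi_\te^n(x)-y_n|\to0$
on a set of positive measure. By Egorov's theorem, the convergence is
uniform on some compact set $A$ of positive measure. Then the diameters
of $\psi^n_\te(A)$ tend to 0, which contradicts~\eqref{fill}. This
proves (3).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
We consider only $a<1$, and $b$ so small that $\log g_b$ is integrable.
Replacing the value 0 of $g_b$ by 1, we may assume that $g_b$ is
positive. For $f\in U_{3r}$ let $\Omega(f)$ be the set of $(a,b)$ for
which the skew product is expanding. By Theorem~\ref{acip}, all those
skew products are $\delta$-chaotic. The sums $S_n$ are jointly measurable
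in $(f,a,b,\te,x)$. Hence, by Fubini's theorem, $\Omega(f)$ is measurable
and
\[
p_n(f)=4^n\Leb\bigl((0,2^{-n}]^2\setminus\Omega(f)\bigr)
\]
is a Borel function of $f$.

Let $f_0\in U_{2r}$. If $n$ is sufficiently large, then
Theorem~\ref{uniform} applies with $\eps=2^{-n}$ to every $g_b$ with
$b\le\eps$. Integrating over $b$ we get
\[
\int p_n(f_0+\xi)\,d\PP(\xi)\le\frac2{\eta\lfloor n/4\rfloor^2}.
\]
Those numbers are summable, so $p_n(f_0+\xi)\to0$ almost surely. If
$f_0\in E\setminus U_{2r}$, then $f_0+\xi$ never belongs to $U_r$. Thus
$\PP$ vanishes on every translate of the Borel set
$\{f\in U_r:p_n(f)\not\to0\}$. For all other $f\in U_r$ the set
$\Omega(f)$ has density 1 at the origin, because for
$2^{-n-1}<\eps\le2^{-n}$ the relative measure of its complement in
$(0,\eps]^2$ is at most $4p_n(f)$.
\end{proof}

The class $C^2$ was used in an essential way in Lemma~\ref{slow}. A
smoother perturbation on an interval of length $2^{-j}$ moves the
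critical point by much less than $2^{-j}$. This leaves two problems open.

\begin{question}
Is Theorem~\ref{main} true if $E$ is replaced by the space of $C^k$
functions with $k\ge3$?
\end{question}

\begin{question}
Is its conclusion true for $f(x)=4x(1-x)$ and the cosine forcing over
almost every rotation?
\end{question}

\end{document}
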